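\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\varepsilon}
\newcommand{\En}{\mathcal{E}}
\newcommand{\Hm}{\mathcal{H}^m}
\newcommand{\Cy}{\mathcal{C}}
\newcommand{\bC}{\mathbf{C}}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\reg}{reg}
\DeclareMathOperator{\sing}{sing}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\id}{id}

\swapnumbers
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem*{theorem*}{Theorem}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\numberwithin{equation}{section}

\title[Phase transitions and embedded minimal hypersurfaces]
{A direct route from phase transitions to embedded minimal hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

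\begin{document}

\begin{abstract}
Guaraco showed that solutions of the Allen--Cahn equation with bounded energy
and Morse index concentrate on an embedded minimal hypersurface, and deduced
the Almgren--Pitts existence theorem. We give a short proof of these results in
every dimension $n\ge3$. It does not use the regularity theories of
Wickramasekera and Schoen--Simon, or the convergence theorem of
Hutchinson--Tonegawa. Their place is taken by one test function in the
stability inequality, which bounds the whole second fundamental form of a
typical level set in terms of the tilt-excess.
\end{abstract}

\maketitle

\section{Introduction}

The stationary Allen--Cahn equation
\begin{equation}\label{AC}
\e^2\Delta u=W'(u),
\end{equation}
with $W$ a double-well potential such as $\frac14(1-u^2)^2$, describes two
phases $u\approx\pm1$ separated by a layer of width $\e$. Its solutions are the
critical points of
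\[
\En_\e(u)=\int\e\frac{|\nabla u|^2}{2}+\frac{W(u)}{\e}.
\]
Since the work of Modica \cite{Modica87} and Sternberg \cite{Sternberg} this
energy has served as an approximation of $2\sigma$ times the area of the layer,
where $\sigma=\int_{-1}^1\sqrt{W/2}$. For solutions that do not minimize, the
basic result is due to Hutchinson, Tonegawa and Wickramasekera.

\begin{theorem*}[\cite{HT,Tonegawa,TW}]
In a domain of $\R^n$, uniformly bounded solutions of \eqref{AC} with bounded
energy concentrate, along a subsequence $\e\to0$, on a stationary integral
varifold. If they are stable, its support is an embedded minimal hypersurface
off a set of dimension at most $n-8$.
\end{theorem*}

Guaraco \cite{Guaraco} carried this over to closed manifolds and to solutions
of bounded index (see \ref{main} for the precise statement).

\begin{thmA}
Let $M$ be a closed Riemannian manifold of dimension $n\ge3$, and let $u_k$
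solve \eqref{AC} on $M$ with $\e=\e_k\to0$. If the energies and Morse indices
are bounded, then along a subsequence the level sets of $u_k$ converge to a
minimal hypersurface, which is smooth and embedded off a closed set of
Hausdorff dimension at most $n-8$.
\end{thmA}

He applied it to mountain-pass solutions. Let $c_\e$ be the min-max value of
$\En_\e$ over the paths in $H^1(M)$ from $-1$ to $1$.

\begin{thmB}
Every closed Riemannian manifold of dimension $n\ge3$ carries a stationary
integral varifold $V$ such that
\begin{enumerate}
\item[(i)] $0<\|V\|(M)=\frac1{2\sigma}\liminf_{\e\to0}c_\e<\infty$;
\item[(ii)] $\reg V$ is an embedded minimal hypersurface;
\item[(iii)] $\sing V$ is empty if $n\le7$, and has Hausdorff dimension at most
$n-8$ otherwise.
\end{enumerate}
\end{thmB}

This contains the existence theorem of Almgren, Pitts \cite{Pitts} and
Schoen--Simon \cite{SS}.

We give a short proof of Theorems A and B, under the hypotheses of
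\cite{Guaraco}. We quote only classical results: the monotonicity formula,
Allard's theorems, dimension reduction, Simons' theorem on cones, elliptic
regularity and the mountain-pass theorem. They are stated in Sections
\ref{prelim} and \ref{minmax}. The comparisons with other min-max theories made
in \cite{Guaraco} are not treated here.

The min-max part of \cite{Guaraco} is elementary, and the difficulty lies in
the regularity of the limit. The established argument (see the summary in
\cite{LPS}) goes through \cite{HT,Tonegawa,TW} to Wickramasekera's theory of
stable varifolds \cite{Wic}, which takes over 160 pages and itself relies on
\cite{SS}. Bellettini \cite{Bellettini} has found a short proof of the
Schoen--Simon theorem. It assumes a small singular set, and this is what one
does not know about a limit-interface.

The work closest to ours is that of Liu, Luo, Wang, Wei, Wei and Wu
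\cite{LLWWWW}, which builds on \cite{Wang,FS}. In Euclidean domains of
dimension at most $10$ they prove more than we do: stable solutions that
converge to a hyperplane have zero sets made of smooth graphs. They too use
higher integrability of the tilt and harmonic approximation of each layer.
Their argument descends to the scale $\e$, where it analyses a Toda system, and
the bound on the dimension comes from there. We let $\e\to0$ first and never
study the interaction between layers.

\subsection*{Technical remark}
Suppose that the limit-interface is close to the hyperplane $\{z=0\}$ of
$\R^n=\{(y,z)\}$, and that its tilt $\tau$ has small $L^2$ norm $E$. Using
$|\nabla u|$ as a test function for stability, Sternberg--Zumbrun \cite{SZ}
bound the second fundamental form $A$ of the level sets in $L^2$, but not by a
small quantity. Using $|D_yu|$, Tonegawa \cite{Tonegawa} obtains the analogue
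of Schoen's inequality \cite[Lemma 1]{SS}. This bound is of order $E$, but the
level sets are not minimal and it misses one component of $A$: the one that
bends two sheets away from a crossing. We use instead
\[
\sqrt{|D_yu|^2+E^2u_z^2},\qquad\text{which gives}\qquad
\int\frac{|A|^2}{E^2+\tau^2}\le C .
\]
From this we get $\|A\|_{L^s}\le CE$ on a typical level set, for some $s>1$.
A level set is embedded, so its sheets can be ordered by height, and after
division by $E$ each sheet converges to a function with two weak derivatives.
Such functions have no corners, and stationarity then makes each of them
harmonic. The same compactness lemma, with $E=1$, excludes singular cones made
of half-hyperplanes. We have not found this weighted inequality, or this use of
it, in the literature.

Several other steps adapt known ideas. Discarding the steep part of a
hypersurface and ordering the rest is the scheme of \cite{SS}. Curvature bounds
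on level sets are used to exclude singular cones in \cite{TW}. Our way of
separating sheets that coincide is an elementary case of the locality of mean
curvature \cite{Schatzle}. Lemma \ref{energy} follows \cite{Modica85,HT}, and
the gradient bound for the discrepancy is from \cite{Tonegawa}. That stability
shortens the proof of integrality was shown by De Rosa--Pigati \cite{DRP}; see
also \cite{LPS}. Lemma \ref{stablereg} is the computation of Le \cite{Le} and
Gaspar \cite{Gaspar}. The use of annuli, the removal of isolated points and the
min-max scheme follow \cite{Pitts,DT,Guaraco}.

\subsection*{Organization}
In Section \ref{prelim}, we fix notation and state the results we quote.

In Section \ref{convergence}, we construct the limit-interface and approximate
it by level sets.

In Section \ref{regularity}, we deduce Theorem A from two local statements,
Theorem \ref{slope} and Proposition \ref{graphs}.

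In Section \ref{minmax}, we prove Theorem B.

In Sections \ref{sheets}, \ref{curvature} and \ref{decay}, we prove the two
local statements.

\section{Notation and preliminaries}\label{prelim}

\subsection{Notation}
The manifold $(M,g_M)$ is smooth, closed and connected, of dimension
$n=m+1\ge3$. We write

\medskip
\begin{tabular}{ll}
$q$ & the function $\sqrt{2W}$, so that $\int_{-1}^1q=2\sigma$\\
$B_r(x)$ & a geodesic ball\\
$D_r(y)$, $D_r$ & a ball of $\R^m$, centred at $y$ or at $0$; $\omega_m=|D_1|$\\
$\pi$ & the projection $(y,z)\mapsto y$ of $\R^m\times\R$\\
$p$ & the slope of a hyperplane $\{z=p\cdot y\}$; $|p|=\infty$ if it is vertical\\
$A$, $\vec H$ & second fundamental form and mean curvature vector.
\end{tabular}
\medskip

\subsection{The theory of varifolds}
All varifolds have dimension $m$, and a hypersurface is identified with its
varifold of multiplicity one. The regular set $\reg V$ consists of the points
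near which $\spt V$ is a smooth embedded hypersurface, and
$\sing V=\spt V\setminus\reg V$. The following facts are in
\cite{Allard,Simon,White}; they apply in $M$ through an isometric embedding.

\smallskip
\noindent\textbf{(V1)} \emph{Monotonicity.}
There are $r_M,C>0$, valid for all the metrics $\ell^2g_M$ with $\ell\ge1$,
with the following property. Let $V$ be a stationary integral varifold in $U$.
Let $w\ge0$ be a bounded Borel function and $\lambda$ a Radon measure with
\begin{equation}\label{wlambda}
\Big|\int w\,\Div_VY\,d\|V\|\Big|\le\int|Y|\,d\lambda
\qquad\text{for all vector fields }Y\in C^1_c(U).
\end{equation}
If $B_r(x)\Subset U$ and $r\le r_M$, then
\begin{equation}\label{meanvalue}
w(x)\le Cr^{-m}\int_{B_r(x)}w\,d\|V\|+C\int_0^rt^{-m}\lambda(B_t(x))\,dt
\end{equation}
for $\|V\|$-a.e.\ $x$, and for every $x\in\spt V$ if $w$ is continuous. (This
is the monotonicity formula for the varifold $wV$.) Moreover
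$C^{-1}\le t^{-m}\|V\|(B_t(x))\le Cr^{-m}\|V\|(B_r(x))$ for $x\in\spt V$ and
$t\le r$. In particular, when stationary integral varifolds converge, their
supports converge locally in the Hausdorff sense.

\smallskip
\noindent\textbf{(V2)} \emph{Allard's theorems.}
A limit of integral varifolds with locally bounded mass and first variation is
integral. A stationary varifold with positive density almost everywhere is
rectifiable. A stationary integral varifold is regular at each point of density
one.

\smallskip
\noindent\textbf{(V3)} \emph{Dimension reduction.}
The tangent cones of a stationary integral varifold are stationary integral
cones. The \emph{spine} of a cone is the largest subspace along which it is
translation invariant. Its tangent cones at points off the spine have larger
spines. The points at which every tangent cone has a spine of dimension at most
$d$ form a set of Hausdorff dimension at most $d$.

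\subsection{Minimal hypersurfaces}\label{minimal}
A Lipschitz weak solution of the minimal surface equation of a smooth metric is
smooth, with interior estimates. Two ordered solutions on a connected domain
are equal or have disjoint graphs \cite{GT}. By Simons' theorem \cite{Simons},
a stable minimal hypercone of $\R^d$, $3\le d\le7$, that is smooth and embedded
off the origin is a hyperplane.

\section{Convergence of phase transitions}\label{convergence}

In this section we state Theorem A precisely, construct the limit-interface,
and show that it is a limit of level sets with curvature bounded in $L^2$.

\subsection{Assumptions}
\begin{itemize}
\item[A.] $W\in C^3(\R)$ is nonnegative and has exactly three critical points:
nondegenerate minima at $\pm1$, where $W=0$, and a local maximum
$\gamma\in(-1,1)$.
\item[B.] $u_k\in C^3(M)$ solves \eqref{AC} with $\e=\e_k\to0$, and
$\sup_k\En_{\e_k}(u_k)<\infty$.
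\item[C.] The form $\int|\nabla\phi|^2+\e_k^{-2}W''(u_k)\phi^2$ has index at
most $I$ on $H^1(M)$, for all $k$.
\end{itemize}
We call $u_k$ \emph{stable} in $U$ if this form is nonnegative on $C^1_c(U)$.

\subsection{The associated varifolds}
We often drop the index $k$. Put $\nu=\nabla u/|\nabla u|$ where
$\nabla u\neq0$, and
\[
e=\e\frac{|\nabla u|^2}2+\frac{W(u)}\e,\qquad
\xi=\e\frac{|\nabla u|^2}2-\frac{W(u)}\e,\qquad
\mu_k=\e|\nabla u|^2\,d\mathrm{vol}.
\]
As in \cite{HT,Guaraco}, the level sets of $u_k$ are averaged into the varifold
\[
V_k(\Phi)=\frac1{2\sigma}\int\Phi(x,\nu^\perp)\,q(u)|\nabla u|.
\]

\begin{theorem}\label{main}
Assume A, B and C. Along a subsequence,
\begin{enumerate}
\item $V_k$ converges to a stationary integral varifold $V$, and
$e_k\to2\sigma\|V\|$ as measures;
\item $\{u_k=t\}\to\spt V$ in the Hausdorff sense, for every $t\in(-1,1)$;
\item $\reg V$ is minimal, and $\sing V$ is empty if $n\le7$ and has Hausdorff
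dimension at most $n-8$ otherwise.
\end{enumerate}
\end{theorem}

Parts (1) and (2) are proved below, and part (3) in Section \ref{regularity}.
We pass to a subsequence along which $V_k\to V$, $e_k\to\mu$ and
$|\xi_k|\to\bar\xi$ as measures. Call an open set \emph{admissible} if
infinitely many $u_k$ are stable in it. When working in such a set we keep only
those $k$.

\begin{lemma}\label{annuli}
Each $x\in M$ has a radius $r>0$ such that $B_r(x)\setminus\overline{B_s(x)}$
is admissible for all $s\in(0,r)$. Hence there is a finite set $\mathcal F$
outside which every point has an admissible neighbourhood.
\end{lemma}

\begin{proof}
Otherwise there are $I+1$ disjoint annuli about $x$, none of them admissible.
For large $k$, $u_k$ is unstable in all of them, against C. Now cover $M$ by
finitely many of the balls $B_r(x)$ and let $\mathcal F$ be the set of centres.
\end{proof}

Multiplying \eqref{AC} by $\langle Y,\nabla u\rangle$ and integrating gives,
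for every vector field $Y$,
\begin{equation}\label{stress}
\int\Div_{\nu^\perp}Y\,d\mu_k=\int\xi\,\Div Y.
\end{equation}

\begin{lemma}\label{energy}
Assume A and B, and let $\delta>0$ be small.
\begin{enumerate}
\item[(i)] $|u_k|\le1$ and $\xi_k\le C\e_k$.
\item[(ii)] $\mu(B_r(x))\le Cr^m$.
\item[(iii)] If $k$ is large and $|u_k(x)|\le1-\delta$, then
$\int_{B_r(x)}e_k\ge c_\delta r^m$ for $\e_k\le r\le r_M$, with $c_\delta>0$.
\item[(iv)] $\int_{\{|u_k|>1-\delta\}}e_k\le C(\delta+\e_k)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The maximum principle gives $|u|\le1$. Take $K>0$ with $\Ric\ge-K$, and put
$G(u)=K\e^2(u-\gamma)^2$, so that $G'W'\le0$ on $[-1,1]$. Suppose that
$\nabla u\ne0$ at a maximum point of
$\mathcal P=\frac{\e^2}2|\nabla u|^2-W(u)+G(u)$. There $\nabla\mathcal P=0$
gives $\e^2|\nabla^2u|\ge|W'-G'|$, and Bochner's formula gives
\[
\Delta\mathcal P\ge\e^{-2}G'(G'-W')+K\e^2|\nabla u|^2>0,
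\]
which is impossible. So $\mathcal P\le\max_{[-1,1]}G\le4K\e^2$, and (i)
follows.

Let $d$ be the distance from $x$ and $\mathcal I(r)=\int_{B_r(x)}e$. Use
$Y=\psi(d)\,d\,\nabla d$ in \eqref{stress} and let $\psi$ tend to the indicator
of $[0,r]$. We get
$r\mathcal I'\ge(m-Cr^2)\mathcal I-\int_{B_r(x)}\xi$. By (i), the function
$\exp(Cr)\,r^{-m}\mathcal I(r)+C\e r$ is nondecreasing. This proves (ii). It
also proves (iii): by (i) $|\nabla u|\le C/\e$, so $W(u)$ is bounded below on a
ball about $x$ of radius comparable to $\e$.

Multiplying \eqref{AC} by $u-\gamma$ gives
$\e^{-1}\int|W'(u)(u-\gamma)|=\mu_k(M)\le C$. Where $|u|>1-\delta$ we have
$W(u)\le C\delta|W'(u)(u-\gamma)|$. Since $e=2W/\e+\xi$, (iv) follows.
\end{proof}

All our curvature bounds come from the next inequality.

\begin{lemma}\label{stability}
Let $u_k$ be stable in $U$, let $\phi\in C_c^\infty(U)$, and let $\Lambda$ be a
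smooth field of positive definite symmetric endomorphisms on $U$. Put
$Z=\phi^2\Lambda\nu$ and $\psi=\phi\langle\Lambda\nu,\nu\rangle^{1/2}$. Then
\begin{equation}\label{general}
\int\langle\nabla\nu,\nabla Z\rangle+\Ric(\nu,Z)\,d\mu_k
\le\int|\nabla\psi|^2\,d\mu_k.
\end{equation}
For $\Lambda=\id$ this is the Sternberg--Zumbrun inequality
\begin{equation}\label{SZ}
\int\big(|\nabla\nu|^2+\Ric(\nu,\nu)\big)\phi^2\,d\mu_k
\le\int|\nabla\phi|^2\,d\mu_k.
\end{equation}
\end{lemma}

\begin{proof}
Let $a=|\nabla u|$. Test the identity
$\Delta\nabla u=\e^{-2}W''(u)\nabla u+\Ric(\nabla u)$ with the $C^2$ field
$aZ=\phi^2\Lambda\nabla u$, and use the Lipschitz function $a\psi$ in the
stability inequality. Since $\langle\nu,Z\rangle=\psi^2$,
\[
\int\langle\nabla(a\nu),\nabla(aZ)\rangle+a^2\Ric(\nu,Z)
=-\int\e^{-2}W''(u)a^2\psi^2\le\int|\nabla(a\psi)|^2 .
\]
The integrands vanish a.e.\ on $\{a=0\}$. Elsewhere the terms containing
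$\nabla a$ are $\psi^2|\nabla a|^2+a\langle\nabla a,\nabla\psi^2\rangle$ on
both sides, and they cancel.
\end{proof}

\begin{proposition}\label{levels}
Parts (1) and (2) of Theorem \ref{main} hold. Moreover, let $U$ be admissible,
let $U'\Subset U$ be open, and let $G_k\ge0$ be Borel functions with
$\limsup\int_{U'}G_k\,d\mu_k\le K$. Then there are $t_k\in[-\frac12,\frac12]$,
embedded $C^2$ hypersurfaces $\Sigma_k\subset U'\cap\{u_k=t_k\}$ with unit
normal $\nu$, and $\eta_k\in C^1(\Sigma_k,[0,1])$ with $\spt\eta_k$ closed in
$U'$, such that
\begin{enumerate}
\item[(a)] $\Sigma_k\to V$ as varifolds in $U'$;
\item[(b)] $\int_{\Sigma_k}(1-\eta_k)+|\nabla\eta_k|\to0$;
\item[(c)] $\limsup\int_{\Sigma_k}G_k\le CK$, where $C$ depends only on $W$;
\item[(d)] $\int_{\Sigma_k}\eta_k\langle\vec H,\Phi(x,T_x\Sigma_k)\rangle\to0$
for every continuous, compactly supported map $\Phi(x,T)\in T_xM$ on the
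Grassmann bundle of $U'$.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1: equipartition.} By \eqref{AC},
\[
\nabla\xi=\e(\nabla^2u\,\nabla u-\Delta u\,\nabla u)
=\e|\nabla u|^2\big(\nabla_\nu\nu-(\Div\nu)\nu\big).
\]
So by \eqref{SZ}, $\xi_k$ is locally bounded in $W^{1,1}$ in an admissible set.
Also $\xi_k\to0$ in measure, by Lemma \ref{energy}(iv) and because
$\{|u_k|\le1-\delta\}$ has volume $O(\e_k)$. By Rellich's theorem $\bar\xi$
vanishes off $\mathcal F$. Since $\bar\xi\le\mu$ and $\mu$ has no atoms,
$\xi_k\to0$ in $L^1(M)$. Note that
\begin{equation}\label{equi}
|\nabla u|\,\big|\e|\nabla u|-q(u)\big|\le2|\xi|.
\end{equation}
Hence $\int\Phi(x,\nu^\perp)\,d\mu_k\to2\sigma V(\Phi)$ for continuous $\Phi$,
and $\mu=2\sigma\|V\|$. By \eqref{stress}, $V$ is stationary.

\emph{Step 2: all levels have the same limit.} Put
$\rho=\e|\nabla u|/q(u)$ and $Y=\e\nabla u/q(u)$, so that
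$\Div Y=-2\xi q'(u)/q(u)^2$. For $\phi\in C^1(M)$ let
$a_k(t)=\int_{\{u_k=t\}}\phi\rho\,d\Hm$. For $\psi\in C_c^1(-1,1)$ the coarea
formula gives $\int\psi'a_k\,dt=-\int\psi(u)\Div(\phi Y)$. So the essential
oscillation of $a_k$ on $[-1+\delta,1-\delta]$ is at most
$C_{\delta,\phi}\int(|\xi|+\e|\nabla u|)$, which tends to $0$. Since
$\int_{-1}^1q\,a_k\,dt=\int\phi\,d\mu_k$, Lemma \ref{energy}(iv) yields
\begin{equation}\label{samelimit}
a_k\to\int\phi\,d\|V\|\qquad\text{in }L^\infty_{\rm loc}(-1,1).
\end{equation}
Thus, for large $k$, $u_k$ takes any given value $t\in(-1,1)$ in any given ball
that meets $\spt V$. Together with Lemma \ref{energy}(iii) this proves (2).

\emph{Step 3: choice of a level.} Let
$\Sigma_{k,t}=U'\cap\{u_k=t,\ \rho>\frac14\}$. For $G\ge0$, the coarea formula
and \eqref{equi} give
\[
\int_{-1/2}^{1/2}\int_{\Sigma_{k,t}}G\le C\int_{U'}G\,d\mu_k,\qquad
\int_{-1/2}^{1/2}\int_{\{u_k=t\}}|\rho-1|\le C\int|\xi_k|.
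\]
Take $G=G_k$ and $G=|\nabla\nu|^2$. Choose $t_k$ so that each of the three
inner integrals is at most four times its mean. Choose it also outside the null
sets of \eqref{samelimit}, for a countable dense family of functions $\phi$.
Then $\Sigma_k=\Sigma_{k,t_k}$ satisfies (c), the integrals
$\int_{\Sigma_k}|\nabla\nu|^2$ are bounded, and $\|\Sigma_k\|\to\|V\|$ in $U'$.

Let $\eta_k$ be a smooth function of $\rho$, equal to $0$ for $\rho\le\frac13$
and to $1$ for $\rho\ge\frac12$. The gradient of $\rho$ along $\Sigma_k$ is
$\rho\nabla_\nu\nu$, and $\Sigma_k\cap\{\rho<\frac12\}$ has area $o(1)$. So (b)
follows from the Cauchy--Schwarz inequality.

\emph{Step 4: integrality.} By (b) and the coarea formula, there are
$s_k\in(0,\frac12)$ such that the perimeter of $\{\eta_k>s_k\}$ in $\Sigma_k$,
and the area of its complement, tend to $0$. These sets are integral varifolds
with bounded first variation in $U'$. By (V2), every limit of $\Sigma_k$ is
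integral, and its weight is $\|V\|$. As $\|V\|(\mathcal F)=0$, $V$ has integer
density at least $1$ almost everywhere. By (V2) it is rectifiable, hence
determined by its weight. This proves (1) and (a).

Finally, for $Y\in C^1_c(U')$ we have
$\int\eta_k\langle\vec H,Y\rangle=-\int\Div_{\Sigma_k}(\eta_kY)\to0$, because
$V$ is stationary. Since $\vec H$ is bounded in $L^2$, the upper limit of the
absolute value in (d) is at most a constant times
$\|\Phi(x,T_xV)-Y\|_{L^2(\|V\|)}$. This can be made arbitrarily small.
\end{proof}

By the constancy theorem, $V$ has locally constant multiplicity on $\reg V$,
and so $\reg V$ is minimal.

\begin{lemma}\label{stablereg}
$\reg V$ is stable in every admissible set $U$.
\end{lemma}

\begin{proof}
Extend a compactly supported normal field on $U\cap\reg V$ to a field $Y$,
compactly supported in $U\setminus\sing V$, whose normal derivative vanishes on
$\reg V$. Let $\Psi_t$ be its flow and $J_t$ the Jacobian of $\Psi_t$. Let
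$a_t$ be the length of the unit covector $\langle\nu,\cdot\rangle$ in the
metric $\Psi_t^*g_M$. Then
\[
\En_\e(u\circ\Psi_t^{-1})
=\int\Big(\frac\e2|\nabla u|^2a_t^2+\frac{W(u)}\e\Big)J_t .
\]
The second derivative at $t=0$ is nonnegative. By Step 1 above, it converges to
that of $\sigma\int(a_t^2+1)J_t\,dV$. Now $a_t^2+1=2a_t+(a_t-1)^2$, the
integral $\int a_tJ_t\,dV$ is the mass of $(\Psi_t)_\#V$, and $a_t=1+O(t^2)$
along $V$.
\end{proof}

\section{Regularity of the limit-interface}\label{regularity}

In this section we state two local results and deduce from them part (3) of
Theorem \ref{main}.

\subsection{Pieces}\label{pieces}
Let a chart identify an admissible set with a cylinder $\Cy_1$, where
$\Cy_r=D_r\times J$ and $J$ is a bounded open interval. Give it the metric
$g=\ell^2g_M$, for some $\ell\ge1$. A \emph{piece} is a relatively open and
closed subset $S$ of $\spt V\cap\Cy_1$ whose heights $z$ stay at distance at
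least $1$ from $\partial J$. The chart and $\ell$ are part of the data.

The restriction $V_S$ of $V$ to $S$ is a stationary integral varifold in
$\Cy_1$. Quantities on a piece are measured with $g$. Replacing $g_M$ by $g$
and $\e_k$ by $\ell\e_k$ preserves the equation and stability, so Lemma
\ref{stability} and Proposition \ref{levels} apply, with the same constant in
(c).

Let $X=\nabla z/|\nabla z|$. The \emph{tilt} of a hyperplane with unit normal
$\nu$ is $\tau=(1-\langle\nu,X\rangle^2)^{1/2}$. Fix an integer $N\ge1$. For
$0<E\le\frac1{2n}$, we call a piece \emph{$E$-flat} if
\[
\|g_{ij}-\delta_{ij}\|_{C^2(\Cy_1)}\le E^2,\qquad
\|V_S\|(\Cy_1)\le(N+\tfrac12)\omega_m,\qquad
\int\tau^2\,dV_S\le E^2 .
\]
In that case $\tau=(1+O(E^2))\,|p|/\sqrt{1+|p|^2}$.

\begin{theorem}\label{slope}
For every $N$ there is $E_0>0$ such that every $E_0$-flat piece has slope
$|p|\le1$ almost everywhere in $\Cy_{1/2}$.
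\end{theorem}

\begin{proposition}\label{graphs}
Let $S_j$ be pieces in the same cylinder $\Cy_1$. Suppose that their metrics
converge smoothly to a metric $g$, and that $V_{S_j}\to V_\infty$. If the slope
of $V_\infty$ is essentially bounded in $\Cy_{1/2}$, then in $\Cy_{1/4}$ the
varifold $V_\infty$ is a finite sum of smooth $g$-minimal graphs over
$D_{1/4}$, any two of them equal or disjoint.
\end{proposition}

Taking a constant sequence in the proposition, we obtain:
\begin{equation}\label{sheeting}
\text{\emph{over $D_{1/4}$, an $E_0$-flat piece consists of smooth minimal
graphs of slope $\le1$.}}
\end{equation}

\begin{proof}[Proof of Theorem \ref{main}(3)]
Call a nonzero stationary integral cone $\bC$ in $\R^n$ a \emph{blow-up} if it
is the limit of $V$, read in a sequence of charts with two properties. First,
metrics $\ell_j^2g_M$ with $\ell_j\to\infty$ converge locally smoothly to the
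Euclidean metric. Second, each compact subset of $\R^n\setminus\{0\}$ lies in
an admissible set for large $j$. By Lemma \ref{annuli}, every tangent cone of
$V$ is a blow-up. By a diagonal argument, so is every tangent cone of a blow-up
at a point other than $0$. Below, a hyperplane may have any multiplicity.

\emph{Step 1: flat points.} Suppose a blow-up $\bC$ has a hyperplane of
multiplicity $N$ as a tangent cone at $x\ne0$. By (V1), in a suitable small
cylinder about $x$ the approximating varifolds are $E_0$-flat pieces for large
$j$. By \eqref{sheeting} and \ref{minimal}, $\bC$ is regular at $x$ and the
graphs converge to it smoothly near $x$. In the same way, $V$ is regular at
each point of $M\setminus\mathcal F$ where it has a hyperplane as a tangent
cone.

\emph{Step 2: a blow-up whose spine has dimension $d\ge n-7$ is a hyperplane.}
We use downward induction on $d$; the case $d=n-1$ is clear.

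If $d=n-2$, then $\bC$ is a finite sum of half-hyperplanes. Choose the $z$-axis
so that none of them is vertical and the spine is horizontal. Apply Proposition
\ref{graphs} in a tall cylinder centred at a point of the spine far from $0$.
It shows that $\bC$ is regular at that point, so $\bC$ is a hyperplane.

If $d\le n-3$, write $\bC=\bC_0\times\R^d$. By (V3), induction and Step 1,
$\bC$ is regular off its spine and the convergence is smooth there. Hence $\bC$
is stable there by Lemma \ref{stablereg}. Using wide cutoffs in $\R^d$, we see
that $\bC_0$ is stable as well. Since $3\le n-d\le7$, Simons' theorem applies.

\emph{Step 3: conclusion.} If $n\ge8$, the result follows from Steps 1 and 2
and (V3). If $n\le7$, these steps give $\sing V\subset\mathcal F$.

Let $n\le7$ and $x\in\mathcal F\cap\spt V$. All tangent cones at $x$ are
hyperplanes, and the convergence to them is smooth off the origin. So for small
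$r$ the hypersurface $\spt V\cap B_r(x)\setminus\{x\}$ is transverse to all
spheres about $x$. It therefore has finitely many components $\Gamma_i$, and
each meets every such sphere in a nonempty connected set. Along a sequence that
converges to a tangent cone, each $\Gamma_i$ is then a single graph over an
annulus of that hyperplane, so $\Gamma_i$ has density one at $x$. It is
stationary across $x$, because $\Hm(\Gamma_i\cap B_s(x))\le Cs^m$ and $m\ge2$.
By (V2), $\Gamma_i\cup\{x\}$ is smooth. Two of these hypersurfaces would be
tangent at $x$ and disjoint elsewhere. They would be ordered, since a punctured
$m$-disc is connected, and this contradicts \ref{minimal}. So there is only
one, and $x\in\reg V$.
\end{proof}

\section{Min-max for phase transitions}\label{minmax}

In this section we prove Theorem B. We quote the mountain-pass theorem in the
following form \cite[Chapter 10]{Ghoussoub}. Consider a $C^2$ functional on a
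Hilbert space that satisfies the Palais--Smale condition and has Fredholm
Hessian at its critical points. If the min-max value over the paths joining two
points exceeds the values at those points, then it is attained at a critical
point of index at most $1$.

\begin{proposition}\label{mp}
For each $\e>0$ there is a solution $u_\e\in C^3(M)$ of \eqref{AC} with energy
$c_\e$ and index at most $1$. Moreover
$0<\liminf_{\e\to0}c_\e\le\limsup_{\e\to0}c_\e<\infty$.
\end{proposition}

\begin{proof}
Replace $W(s)$ by $\frac12W''(\pm1)(s\mp1)^2$ for $\pm s>1$. This does not
change $c_\e$, since truncating a path at $\pm1$ does not raise its energy. The
new functional is $C^2$ and coercive on $H^1(M)$. Its gradient and its Hessian
are compact perturbations of a linear isomorphism, which gives the
Palais--Smale and Fredholm properties. The constants $\pm1$ are nondegenerate
minima, so $c_\e>0$. The resulting critical point has $|u_\e|\le1$ by the
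maximum principle, so it solves the original equation, and it is $C^3$ by
elliptic regularity.

Let $d$ be the distance from a point $o$. The Jacobian of $\exp_o$ is bounded
on the ball of radius $\operatorname{diam}M$, so
$\operatorname{vol}\{|d-t|<\delta\}\le C\delta$ for all $t$ and $\delta$. Hence
\[
t\mapsto\max\{-1,\min\{1,(t-d)/\e\}\},\qquad
-\e\le t\le\operatorname{diam}M+\e,
\]
is a continuous path from $-1$ to $1$ with energy at most $C$. This is the
upper bound.

Since $\int W'(u_\e)=0$ and $u_\e\not\equiv\pm1$, the function $u_\e$ takes the
value $\gamma$. Lemma \ref{energy}(iii) gives the lower bound.
\end{proof}

Theorem B follows by applying Theorem \ref{main} to a sequence $u_{\e_k}$ with
$c_{\e_k}\to\liminf c_\e$.

\section{Proof of Proposition \ref{graphs}: Ordered sheets}\label{sheets}

In this section we prove a compactness lemma for embedded hypersurfaces and
apply it to level sets.

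\subsection{Approximating a piece}\label{approx}
Let $S$ be a piece and $r<1$. Choose a smooth $\varphi_S:\Cy_1\to[0,1]$ equal
to $1$ near $S$, and to $0$ near the rest of $\spt V$ and near the top and
bottom of $\Cy_1$. Let $\phi=\phi_0(y)\varphi_S$, where
$\phi_0\in C^\infty_c(D_1)$ is a fixed cutoff equal to $1$ on $D_r$. Since
$\nabla\varphi_S=0$ near $\spt V$, it contributes nothing as $k\to\infty$, and
\eqref{SZ} gives
\begin{equation}\label{SZpiece}
\limsup_k\int\phi^2|\nabla\nu|^2\,d\mu_k\le C\|V_S\|(\spt\phi_0\times J).
\end{equation}
Here $C$ depends only on $W$, $r$ and $C^2$ bounds for $g$ and $g^{-1}$.

Apply Proposition \ref{levels} with $U'=\Cy_r\cap\{\varphi_S>\frac12\}$. By
Lemma \ref{energy}(iii), for large $k$ the hypersurface $\Sigma_k$ stays away
from $\{\varphi_S=\frac12\}$. So $\pi:\spt\eta_k\to D_r$ is proper, and
(a)--(d) hold in $\Cy_r$ with $V_S$ in place of $V$. We call these $\Sigma_k$
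\emph{approximations of $S$ over $D_r$}.

The next lemma is Euclidean. In it, functions on $\Omega_j$ and their
derivatives are extended by zero.

\begin{lemma}\label{compact}
Let $D_*\subset\R^m$ be a ball, $s>1$, $L>0$ and $0<E_j\le1$. Let
$\Sigma_j\subset D_*\times\R$ be embedded $C^2$ hypersurfaces of bounded area.
Let $\eta_j\in C^1(\Sigma_j,[0,1])$ be such that $\pi:\spt\eta_j\to D_*$ is
proper. Assume
\begin{gather*}
\|A\|_{L^s(\Sigma_j)}+\int_{\Sigma_j}\min\{|p|,1\}\le CE_j,\qquad
\Hm(\Sigma_j\cap\{|p|>L\})\to0,\\
\int_{\Sigma_j}(1-\eta_j)\to0,\qquad\int_{\Sigma_j}|\nabla\eta_j|=o(E_j).
\end{gather*}
Then, along a subsequence, there are an integer $Q\ge0$, open sets
$\Omega_j\subset D_*$ with $|D_*\setminus\Omega_j|\to0$, and $C^2$ functions
$f^j_1<\dots<f^j_Q$ on $\Omega_j$ with $|Df_i^j|\le2L$, whose graphs lie in
$\Sigma_j$ and cover it up to area $o(1)$. Moreover
\[
\arctan\frac{f^j_i}{E_j}\to w_i\ \text{ a.e.},\qquad
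\frac{Df^j_i}{E_j}\to P_i\ \text{ a.e.},\qquad
\frac{D^2f^j_i}{E_j}\rightharpoonup DP_i\ \text{ in }L^s,
\]
where $w_i,P_i\in W^{1,1}(D_*)$ and $Dw_i=\cos^2(w_i)P_i$.
\end{lemma}

\begin{proof}
Let $\zeta=\eta_j\kappa$, where $\kappa$ is a smooth $[0,1]$-valued function of
the tangent plane, equal to $1$ for $|p|\le L$ and to $0$ for $|p|\ge2L$. By
H\"older's inequality $\int_{\{|p|>L\}}|A|=o(E_j)$. Hence
$\int|\nabla\zeta|=o(E_j)$ and $\int(1-\zeta)\to0$.

We count the sheets by summing over the fibres of $\pi$ in $\Sigma_j$:
\[
n_j(y)=\sum_{\pi(x)=y}\zeta(x),\qquad
b_j(y)=\sum_{\pi(x)=y}\zeta(x)(1-\zeta(x)).
\]
On $\spt\zeta$ the map $\pi$ is proper, and near each point of $\spt\zeta$ it
is a local diffeomorphism. So $n_j$ and $b_j$ are $C^1$. By the area formula,
$\int n_j\le C$, $\int b_j\to0$ and $\int|Dn_j|+|Db_j|=o(E_j)$. By Poincar\'e's
inequality, a subsequence of $n_j$ converges in $L^1$ to a constant $Q$. The
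number of points over $y$ with $\zeta>\frac12$ differs from $n_j(y)$ by at most
$2b_j(y)$, so $Q$ is an integer.

Put
\[
\beta_j=|n_j-Q|+4b_j,\qquad\Omega_j=\{\beta_j<1\},\qquad
\chi_j=(1-2\beta_j)_+ .
\]
Then $\chi_j$ is locally Lipschitz and supported in $\Omega_j$. It tends to $1$
in $L^1$, and $\int|D\chi_j|=o(E_j)$. Over a point of $\Omega_j$ there is no
point with $\zeta=\frac12$, and there are exactly $Q$ with $\zeta>\frac12$. So
$\{\zeta>\frac12\}$ is a $Q$-fold covering of $\Omega_j$. Because $\Sigma_j$ is
embedded, ordering each fibre by height defines $C^2$ functions
$f_1^j<\dots<f_Q^j$. The rest of $\Sigma_j$ has area at most
$2\int(1-\zeta)+C\int_{D_*\setminus\Omega_j}n_j$, which tends to $0$.

Write $f=f^j_i$. Then $\|Df\|_{L^1}+\|D^2f\|_{L^s}\le CE_j$, and
\begin{align*}
D(\chi_jDf/E_j)&=\chi_jD^2f/E_j+o(1),\\
D(\chi_j\arctan(f/E_j))&=\cos^2(\arctan(f/E_j))\,\chi_jDf/E_j+o(1),
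\end{align*}
where the errors contain $D\chi_j$ and tend to $0$ in $L^1$. Rellich's theorem
and weak compactness in $L^s$ finish the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{graphs}]
Approximate each $S_j$ over $D_{1/2}$, with $G_k=|\nabla\nu|^2$. By
\eqref{SZpiece} and a diagonal argument we get hypersurfaces
$\Sigma_j\to V_\infty$ that satisfy (b) and have $\|A\|_{L^2}\le C$. Their
Euclidean second fundamental forms are bounded by $C(1+|A|)$. Lemma
\ref{compact} applies over $D_{1/4}$, with $E_j=1$, $s=2$, and $L$ larger than
the slope of $V_\infty$.

The heights are bounded, so $v_i=\tan w_i$ is bounded and $Dv_i=P_i$. Thus
$v_1\le\dots\le v_Q$ are Lipschitz functions in $W^{2,2}$. By dominated
convergence, $V_\infty$ is the sum of their graphs.

Let $\mathcal M$ be the Euler--Lagrange operator of the $g$-area of graphs, so
that $\mathcal M(v_i)\in L^2$. Since $V_\infty$ is stationary, testing with
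$\phi_1(y)\phi_2(z)\partial_z$ gives $\sum_i\phi_2(v_i)\mathcal M(v_i)=0$ a.e.
Let $\phi_2$ run through a countable dense family. We find that, for a.e.\ $y$
and every $i$,
\[
\sum_{l\,:\,v_l(y)=v_i(y)}\mathcal M(v_l)(y)=0 .
\]
The first and second derivatives of $v_l$ and $v_i$ agree a.e.\ on
$\{v_l=v_i\}$, so all terms of this sum are equal. Hence $\mathcal M(v_i)=0$,
and \ref{minimal} applies.
\end{proof}

\section{Proof of Theorem \ref{slope}: Curvature estimate}\label{curvature}

In this section we prove the estimate described in the technical remark. Fix
radii $\frac78<r_0<r_1<r_2<1$ with $(N+1)r_0^m>N+\frac12$, and exponents
\[
\alpha=2+\frac2m,\qquad\frac1s=\frac12+\frac1\alpha<1 .
\]
From now on constants may depend on $M$, $W$ and $N$, but not on the piece or
on $E$.

\begin{proposition}\label{key}
Let $S$ be an $E$-flat piece. Then
$\|\tau\|_{L^\alpha(V_S;\,\Cy_{r_1})}\le CE$, and $S$ has approximations over
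$D_{r_0}$ that satisfy, for large $k$,
\[
\Hm(\Sigma_k)\le C,\qquad
\|\tau\|_{L^\alpha(\Sigma_k)}+\|A\|_{L^s(\Sigma_k)}\le CE .
\]
\end{proposition}

\begin{proof}
\emph{Step 1: the test function.} Take $\phi$ as in \ref{approx}, with $r=r_2$.
Use \eqref{general} with $\Lambda=\id-c\,X\otimes X$, where $c=1-E^2$. Put
\[
h=\langle\nu,X\rangle,\qquad\beta=\langle\nabla\nu,X\rangle,\qquad
F^2=1-ch^2=E^2+c\tau^2 .
\]
Then $Z=\phi^2(\nu-chX)$, $\psi=\phi F$ and $F\nabla F=-ch\nabla h$. Flatness
gives $|\nabla X|+|\Ric|\le CE^2$. Since $\nu$ and $X$ have unit length,
\[
|\beta|\le\tau|\nabla\nu|,\qquad
|\nabla h-\beta|=|\langle\nu,\nabla X\rangle|\le CE^2\tau .
\]
Let $\mathcal R=E^2\big(|\nabla\phi^2|+\phi^2+\phi^2|\nabla\nu|\big)$. Using
$c\tau^2\le F^2$, we compute
\begin{align*}
\langle\nabla\nu,\nabla Z\rangle
&=\phi^2\big(|\nabla\nu|^2-c|\beta|^2\big)
-ch\langle\beta,\nabla\phi^2\rangle+O(\mathcal R),\\
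|\nabla\psi|^2
&=F^2|\nabla\phi|^2+\phi^2\frac{c^2h^2}{F^2}|\beta|^2
-ch\langle\beta,\nabla\phi^2\rangle+O(\mathcal R).
\end{align*}
Since $c+c^2h^2/F^2=c/F^2$, inequality \eqref{general} becomes
\[
\int\phi^2G\,d\mu_k\le\int F^2|\nabla\phi|^2+C\mathcal R\,d\mu_k,\qquad
G:=|\nabla\nu|^2-\frac{c|\beta|^2}{F^2}.
\]
By flatness and \eqref{SZpiece}, the upper limit of the right side is at most
$CE^2$.

We bound $G$ from below in two ways. First,
\begin{equation}\label{G1}
G\ge\Big(1-\frac{c\tau^2}{F^2}\Big)|\nabla\nu|^2
=\frac{E^2}{F^2}|\nabla\nu|^2 .
\end{equation}
Second, where $\tau>0$, choose an orthonormal basis
$\mathbf e_1,\dots,\mathbf e_m$ of $\nu^\perp$ such that the projection of $X$
is $X^\top=\tau\mathbf e_m$. Then
$\beta=\tau\langle\nabla\nu,\mathbf e_m\rangle$, so
$G\ge\sum_{a<m}|\langle\nabla\nu,\mathbf e_a\rangle|^2$. Thus $G^{1/2}$ bounds
every entry of the symmetric operator $A=\nabla\nu|_{\nu^\perp}$ except
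$A_{mm}$, and $A_{mm}=H-\sum_{a<m}A_{aa}$, where $H=\operatorname{tr}A$. Hence
\begin{equation}\label{G2}
|AX^\top-HX^\top|\le C\tau\,G^{1/2}.
\end{equation}
By Proposition \ref{levels}(c), $S$ has approximations over $D_{r_2}$ with
$\limsup\int_{\Sigma_k}G\le CE^2$.

\emph{Step 2: higher integrability of the tilt.} On $\Sigma_k$ we have
$\vec H=-H\nu$. By \eqref{G2}, the tangential gradient of $\tau^2=1-h^2$ is
\[
-2hAX^\top+O(E^2)
=2\langle\vec H,X\rangle X^\top+O(\tau G^{1/2}+E^2).
\]
For $Y\in C^1_c(\Cy_{r_2})$, apply the divergence theorem to $\eta_k\tau^2Y$
and use (b):
\[
\Big|\int\eta_k\tau^2\Div_{\Sigma_k}Y
+\int\eta_k\big\langle\vec H,\ \tau^2Y+2\langle X^\top,Y\rangle X\big\rangle\Big|
\le C\int|Y|(\tau G^{1/2}+E^2)+o(1).
\]
The second integral tends to $0$ by (d). So $V_S$ and $w=\tau^2$ satisfy
\eqref{wlambda} in $\Cy_{r_2}$, with $\lambda$ a weak limit of the measures
$C(\tau G^{1/2}+E^2)\|\Sigma_k\|$. This measure is supported on $S$. By the
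Cauchy--Schwarz inequality its mass is at most $CE^2$.

Now use \eqref{meanvalue} with a fixed small radius $r$. For a.e.\
$x\in S\cap\Cy_{r_1}$,
\[
\tau^2(x)\le CE^2+C\int_{B_r(x)}\operatorname{dist}(x,x')^{1-m}\,d\lambda(x').
\]
We have $\|V_S\|(B_t(x'))\le Ct^m$ and $(m-1)\alpha/2=m-1/m<m$. So the kernel,
as a function of $x\in B_r(x')$, has bounded norm in $L^{\alpha/2}(\|V_S\|)$.
Minkowski's inequality gives
$\|\tau^2\|_{L^{\alpha/2}(V_S;\,\Cy_{r_1})}\le CE^2$.

\emph{Step 3.} Restrict $\Sigma_k$ to $\Cy_{r_0}$. The bounds on the area and
on $\tau$ follow from (a). By \eqref{G1}, $\|A/F\|_{L^2(\Sigma_k)}\le C$ for
large $k$. Therefore
$\|A\|_{L^s}\le\|A/F\|_{L^2}\|F\|_{L^\alpha}\le CE$.
\end{proof}

\section{Proof of Theorem \ref{slope}: Decay of the tilt}\label{decay}

In this section we show that very flat pieces are close to ordered harmonic
graphs, and that each graph can be split off and becomes flatter at a smaller
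scale. Write $D_*=D_{r_0}$.

\begin{proposition}\label{harmonic}
Let $S_j$ be $E_j$-flat pieces with $E_j\to0$. Along a subsequence there are
$Q\le N$, harmonic maps $P_1,\dots,P_Q:D_*\to\R^m$ with
$\sum_i\int|P_i|^2\le1$, and functions $v_1\le\dots\le v_Q$ on $D_*$, with the
following properties. Each $v_i$ is either identically $+\infty$ or $-\infty$,
or harmonic with $Dv_i=P_i$. For every
$\Phi\in C_c(D_*\times[-\infty,\infty]\times\R^m)$,
\begin{equation}\label{limit}
\int\Phi\Big(y,\frac z{E_j},\frac p{E_j}\Big)\,dV_{S_j}\to
\sum_i\int_{D_*}\Phi(y,v_i,P_i)\,dy .
\end{equation}
For every $K\ge1$,
\begin{equation}\label{tail}
\limsup_j\int_{\Cy_{r_0}\cap\{|p|>KE_j\}}
\Big(1+\frac{\tau^2}{E_j^2}\Big)\,dV_{S_j}\le CK^{-2/m}.
\end{equation}
\end{proposition}

\begin{proof}
Estimate \eqref{tail} follows from the $L^\alpha$ bound on $\tau$. For each
$j$, choose $\Sigma_j$ far enough along the approximations of Proposition
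\ref{key} that the following hold.
\begin{itemize}
\item The integral in (b) is $o(E_j)$.
\item Replacing $V_{S_j}$ by $\Sigma_j$ changes the left side of \eqref{limit}
by $o(1)$, for each $\Phi$ in a countable dense family.
\item $\int_{\Sigma_j}\eta_j\Psi(y,p/E_j)\langle\vec H,\partial_z\rangle=o(E_j)$
for each $\Psi$ in a countable dense family of $C_c(D_*\times\R^m)$. This is
possible by (d).
\end{itemize}
The Euclidean second fundamental form is at most $C(|A|+E_j^2)$, so Lemma
\ref{compact} applies with $L=1$. Dominated convergence gives \eqref{limit},
with $v_i=\tan w_i\in[-\infty,\infty]$. Flatness then gives
$\sum\int|P_i|^2\le1$ and $Qr_0^m\le N+\frac12$, so $Q\le N$.

On the graph of $f=f_i^j$, wherever $\Psi(y,p/E_j)\ne0$ we have $|Df|\le CE_j$,
and so
\[
\langle\vec H,\partial_z\rangle=\Delta f+O(E_j^2)(1+|D^2f|).
\]
The part of $\Sigma_j$ outside the graphs has $\int|\vec H|=o(E_j)$, by
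H\"older's inequality. Dividing the third condition by $E_j$ and passing to the
limit, we get
\[
\sum_i\int\Psi(y,P_i)\Div P_i\,dy=0 .
\]
As in the proof of Proposition \ref{graphs}, it follows that at a.e.\ $y$ the
sum of $\Div P_l(y)$ over those $l$ with $P_l(y)=P_i(y)$ vanishes. Since
$DP_l=DP_i$ a.e.\ on $\{P_l=P_i\}$, we get $\Div P_i=0$. The matrix $DP_i$ is
symmetric, so $P_i$ is harmonic.

Now $Dw_i=\cos^2(w_i)P_i$ shows that $w_i$ is $C^1$. By uniqueness for this
equation along segments, either $w_i$ is constant and equal to $\pm\pi/2$, or
$v_i$ is finite and $Dv_i=P_i$.
\end{proof}

Where $|p|\le KE_j$ we have $\tau=|p|+o(E_j)$. So \eqref{limit} and
\eqref{tail} together let us pass to the limit in the integrals of $1$ and of
$\tau^2/E_j^2$ over smaller discs. Interior estimates give
\begin{equation}\label{interior}
\sum_i|P_i|^2+|DP_i|^2\le C(n)\qquad\text{on }D_{13/16}.
\end{equation}
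We fix $\theta\in(0,\frac1{100})$, small in terms of $n$ only.

\begin{lemma}\label{growth}
There is $E_1>0$ such that, if $S$ is $E$-flat with $E\le E_1$, then for
$x\in S\cap\Cy_{3/4}$ and $t\le\min\{r_M,\frac1{16}\}$,
\[
\int_{B_t(x)}\tau^2\,dV_S\le Ct^{m-1}E^2 .
\]
\end{lemma}

\begin{proof}
We claim that, for $E\le E_1$ and $|y|\le\frac34$, the part of $S$ over
$D_\theta(y)$ becomes a $\theta^{-1/2}E$-flat piece when translated and dilated
by $\theta^{-1}$. The condition on the metric is clear. If the claim fails for
every $E_1$, apply Proposition \ref{harmonic} to counterexamples with $E_j\to0$
and $y_j\to y$. The rescaled masses tend to $Q\omega_m\le N\omega_m$. The
rescaled integrals of $\tau^2/E_j^2$ tend to
$\theta^{-m}\sum_i\int_{D_\theta(y)}|P_i|^2\le C(n)<\theta^{-1}$. This is a
contradiction.

Let $\theta^{l+1}<2t\le\theta^l$. If $\theta^{-l/2}E\le E_1$, apply the claim
$l$ times. It bounds the integral over the disc $D_{\theta^l}(\pi(x))$ by
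$\theta^{l(m-1)}E^2$, as required. Otherwise $t\le E^2/E_1^2$, and the result
follows from $\tau\le1$ and $\|V_S\|(B_t(x))\le Ct^m$.
\end{proof}

The next lemma rules out thin necks between different limit graphs.

\begin{lemma}\label{necks}
In Proposition \ref{harmonic}, suppose that $x_j=(y_j,z_j)\in S_j$, that
$y_j\to y\in\overline{D_{2/3}}$, and that $z_j/E_j\to a\in\R$. Then $a=v_i(y)$
for some $i$.
\end{lemma}

\begin{proof}
If not, choose $\psi\in C^1_c(\R)$ with $\psi\ge0$ and $\psi(a)=1$, such that
every $\psi(v_i)$ vanishes near $y$. Since $V_{S_j}$ is stationary,
$w=\psi(z/E_j)$ satisfies \eqref{wlambda} with
$\lambda=C_\psi E_j^{-1}\tau\|V_{S_j}\|$. By Lemma \ref{growth} and the
Cauchy--Schwarz inequality, $\lambda(B_t(x_j))\le C_\psi t^{m-1/2}$. So
\eqref{meanvalue} gives
\[
\psi(z_j/E_j)\le Cr^{-m}\int_{B_r(x_j)}\psi(z/E_j)\,dV_{S_j}+C_\psi r^{1/2}.
\]
For fixed small $r$ the integral tends to $0$, by \eqref{limit} and
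\eqref{tail}. Hence $1\le C_\psi r^{1/2}$ for all small $r$, which is absurd.
\end{proof}

\begin{lemma}\label{improve}
There is $E_2>0$ with the following property. Let $S$ be $E$-flat with
$E\le E_2$, and let $x\in S\cap\Cy_{1/2}$. Then there are a linear map $R$ with
$|R-\id|\le C(n)E$ and a set $S'$ with $x\in S'\subset S$, such that $S'$ is an
$E/2$-flat piece for the coordinates $\theta^{-1}R(\,\cdot-x)$, the cylinder
$D_1\times(-2,2)$ and the metric $\theta^{-2}g$.
\end{lemma}

\begin{proof}
Take $E_j$-flat pieces $S_j$ with $E_j\to0$, and points
$x_j\in S_j\cap\Cy_{1/2}$. It suffices to prove the conclusion along a
subsequence. Translate vertically so that $x_j=(y_j,0)$, assume
$y_j\to y_\infty$, and apply Proposition \ref{harmonic}.

By Lemma \ref{necks}, some $v=v_i$ vanishes at $y_\infty$. The $v_l$ are
ordered. By the strong maximum principle there is $\kappa>0$ such that each
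$v_l$ either equals $v$ or satisfies $|v_l-v|>3\kappa$ on $\overline{D_{2/3}}$.
By Lemma \ref{necks} again, for large $j$ no point of $S_j\cap\Cy_{2/3}$ has
$\kappa\le|z/E_j-v(y)|\le2\kappa$. So
\[
\tilde S_j=S_j\cap\Cy_{2/3}\cap\{|z/E_j-v(y)|<\kappa\}
\]
contains $x_j$ and is open and closed in $S_j\cap\Cy_{2/3}$.

Let $a=Dv(y_\infty)$. Choose $R_j$ that takes $g(x_j)$ to the Euclidean product
and the hyperplane $\{z=E_ja\cdot y\}$ to $\{z=0\}$. By \eqref{interior} this
can be done with $|R_j-\id|\le C(n)E_j$. The new cylinder lies within distance
$3\theta$ of $x_j$, hence inside $\Cy_{2/3}$. Let $S'_j$ be the part of
$\tilde S_j$ in it. Its heights tend to $0$, so it is a piece.

We check the three conditions of flatness. The new metric is Euclidean at the
origin, so it differs from the Euclidean one by at most
$C(n)\theta E_j^2\le E_j^2/4$ in $C^2$. The set $S'_j$ lies over
$D_{\theta+o(1)}(y_\infty)$, so its rescaled mass is at most $Q\omega_m+o(1)$.
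The new tilt satisfies $\tau'\le C(\tau+E_j)$ everywhere, and
$\tau'=|p-E_ja|+o(E_j)$ where $|p|\le KE_j$. By \eqref{limit}, \eqref{tail} and
\eqref{interior}, in the new metric,
\[
\limsup_jE_j^{-2}\int\tau'^2\,dV_{S'_j}
\le\theta^{-m}\sum_{l\,:\,v_l=v}\int_{D_\theta(y_\infty)}|P_l-a|^2
\le C(n)\theta^2<\frac14 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{slope}]
Let $S$ be $E_0$-flat, with $E_0\le E_2$. Almost every $x\in S\cap\Cy_{1/2}$ is
a Lebesgue point of the tangent plane:
\[
\int_{B_r(x)}|T_{x'}V-T_xV|^2\,d\|V_S\|(x')=o(r^m).
\]
Iterate Lemma \ref{improve} at such a point. We obtain pieces $S^l$ with
$x\in S^l\subset S$, which are $2^{-l}E_0$-flat in coordinates
$\theta^{-l}R^l(\,\cdot-x)$. The linear maps $R^l$ converge, and
$|R^l-\id|\le CE_0$. So the hyperplanes $\Pi_l=(R^l)^{-1}\{z=0\}$ converge to a
hyperplane $\Pi$ of slope at most $CE_0$.

In the original metric, $S^l$ lies in $B_{C\theta^l}(x)$ and has mass at least
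$\theta^{lm}/C$, by (V1). On it, the mean of $|T_{x'}V-\Pi_l|^2$ tends to $0$
by flatness, and the mean of $|T_{x'}V-T_xV|^2$ tends to $0$ by the choice of
$x$. Therefore $T_xV=\Pi$. Its slope is at most $1$ if $E_0$ is small enough.
\end{proof}

This completes the proofs of Theorems A and B.

\end{document}
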